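# Complex structures on products of four-manifolds with a torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed, simply connected, smooth four-manifold. We prove that $M\times\mathbb S^1\times\mathbb S^1$ admits a complex structure if $M$ is not spin, and also if $M$ is spin and satisfies $2\chi(M)\ge 3|\sigma(M)|$. This solves Yau's existence problem for these six-manifolds. The two circles may be replaced by any two odd-dimensional spheres.

## Introduction

Yau's problem [Ya, Problem 52] asks whether every closed almost complex manifold of dimension at least six carries a complex structure. In dimension four the answer is negative, and most four-manifolds are not complex. One may ask whether the four-dimensional obstructions survive multiplication by a torus. Let $M$ be a closed, simply connected four-manifold and let $\mathbb T=\mathbb S^1\times\mathbb S^1$. The product $M\times\mathbb T$ is always almost complex, since it is a spin$^c$ six-manifold. It is complex if $M$ has, up to sign, the intersection form of a simply connected complex surface. We know of no other case in the literature. The twistor construction of LeBrun [Le] concerns products with $\mathbb S^2$, and the complex structures recently found in [A-C], [En], [L-R] and [Vi] live on $\mathbb S^6$.

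We show (Theorem 8.1) that $M\times\mathbb T$ is complex *for every non-spin $M$*, and for every spin $M$ whose Euler characteristic and signature satisfy
$$2\chi(M)\ge 3\,|\sigma(M)|.$$
This covers all connected sums of copies of $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$, including the definite ones. It also covers all connected sums of copies of $\mathbb S^2\times\mathbb S^2$, and spin manifolds of every signature divisible by $16$. Many of these, for instance $\mathbb{CP}^2\#\mathbb{CP}^2$ and $K3\#(\mathbb S^2\times\mathbb S^2)$, are not almost complex for either orientation. The method does not reach the spin manifolds that violate the inequality, such as $K3\#K3$, and we leave that case open.

Our threefolds carry a free holomorphic action of $\mathbb T$, and the four-manifold is the orbit space. The general orbit is totally real. Some special orbits are elliptic curves, and they need not all induce the same orientation on $\mathbb T$. The orbit space therefore looks like a complex surface near some points, and like a complex surface with reversed orientation near others. In particular, blowing up can add either $\langle -1\rangle$ or $\langle +1\rangle$ to its intersection form.

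There are three parts. The first contains two lemmas on torus actions and the linear algebra that we need. The second constructs threefolds fibred in complex two-tori over a curve, and derives two families from them, one by regluing a fibre and one by a Kummer construction. The third computes the topology of the orbit spaces and proves the theorem.

The tools are classical. We start from the twistor family of complex tori of Blanchard [Bl] and Sommese [So], and add a logarithmic term to one of its periods. The singular fibres are filled in by the toric method of Kodaira and Mumford [Ko], [Mu], and the regluing is a twist by a local section, as in Kodaira's theory of elliptic surfaces. The plan of completing a non-algebraic family of two-tori over $\mathbb P^1$, then twisting it to control the fundamental group, is that of [A-C]. We use no result from that paper.

# I. Generalities

### 1. Threefolds with a free torus action

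Write $\mathbb T=\mathbb R^2/\mathbb Z^2$, and let $(e_1,e_2)$ be the standard basis of its Lie algebra.

**Definitions.** A *$\mathbb T$-threefold* is a compact connected complex threefold $X$ with a free action of $\mathbb T$ by biholomorphisms. It is *split* if the principal bundle $X\to X/\mathbb T$ is trivial.

The quotient $M=X/\mathbb T$ is a closed smooth four-manifold. We orient it so that $(e_1,e_2)$, followed by a positive basis of $TM$, gives the complex orientation of $X$. A split $\mathbb T$-threefold is equivariantly diffeomorphic to $M\times\mathbb T$.

**Lemma 1.1.** *Suppose that some homomorphism $H_1(X,\mathbb Z)\to\mathbb Z^2$ restricts to the identity on the first homology group of an orbit. Then $X$ is split.*

*Proof.* In the exact sequence
$$H^1(X,\mathbb Z)\longrightarrow H^1(\mathbb T,\mathbb Z)\longrightarrow H^2(M,\mathbb Z),$$
the second map sends the standard basis to the two Euler classes of the bundle. The first map is onto by hypothesis, so both classes vanish. $\square$

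**Definition.** An orbit is *complex* if it is a complex curve. Its *sign* is $+1$ if $(e_1,e_2)$ is a positive basis for its complex orientation, and $-1$ otherwise.

**Lemma 1.2.** *Let $X'$ be the blow-up of a $\mathbb T$-threefold $X$ along a complex orbit of sign $\varepsilon$. Then $X'$ is a $\mathbb T$-threefold, and it is split if $X$ is. In $M'=X'/\mathbb T$, the image of the exceptional divisor is a sphere of self-intersection $-\varepsilon$. Moreover $\pi_1(M')=\pi_1(M)$, and the intersection forms satisfy*
$$Q_{M'}=Q_M\oplus\langle-\varepsilon\rangle. \tag{1.1}$$

*Proof.* The action lifts to $X'$, and it is free because $X'\to X$ is equivariant. Being split means having an equivariant map to $\mathbb T$, and such a map pulls back.

The image $\Sigma$ of the exceptional divisor is identified with one of its fibres $\mathbb P^1$. Along $\Sigma$ we have $TM'=T\mathbb P^1\oplus\mathcal O(-1)$. The complex orientation of this sum is $\varepsilon$ times the orientation of $M'$, so $\Sigma\cdot\Sigma=-\varepsilon$. A tubular neighbourhood of $\Sigma$ is therefore bounded by a three-sphere. Since $M'\setminus\Sigma$ is diffeomorphic to $M$ minus a point, the last two assertions follow. $\square$

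### 2. The twistor bundle

Let $(e_1,e_2,e_3)$ be the standard basis of $\mathbb C^3$, and let $\langle\ ,\ \rangle$ be the standard complex bilinear form. For $\zeta\in\mathbb C$, set
$$\ell(\zeta)=\bigl(1-\zeta^2,\ i(1+\zeta^2),\ 2\zeta\bigr),\qquad
n(\zeta)=\frac{\bigl(-\zeta-\bar\zeta,\ i(\zeta-\bar\zeta),\ 1-|\zeta|^2\bigr)}{1+|\zeta|^2}. \tag{2.1}$$
The vector $n$ is real and of length one. It extends smoothly to $\mathbb P^1$, with $n(\infty)=-e_3$. The lines $\mathbb C\ell(\zeta)$ extend to a holomorphic line subbundle of $\mathbb P^1\times\mathbb C^3$, whose fibre at infinity is $\mathbb C(-1,i,0)$. Direct computation gives
$$\langle\ell,\ell\rangle=0,\qquad \langle \ell,n\rangle=0,\qquad
n+\frac{\bar\zeta}{1+|\zeta|^2}\,\ell=(-\zeta,\ i\zeta,\ 1). \tag{2.2}$$

Let $V\to\mathbb P^1$ be the holomorphic quotient bundle, with fibres $V_\zeta=\mathbb C^3/\mathbb C\ell(\zeta)$. We keep the names $e_1,e_2,e_3,n$ for the induced sections of $V$.

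**Definition.** The *height* of $w\in V_\zeta$ is the real number $h(w)=\operatorname{Im}\langle w,n(\zeta)\rangle$.

It is well defined by (2.2).

**Lemma 2.1.** *The section $n$ of $V$ is holomorphic, and $h(in)=1$. In every fibre, $(e_1,e_2,e_3)$ is a real basis of the kernel of $h$.*

*Proof.* By the last identity in (2.2), the section $n$ is holomorphic over $\mathbb C$. It is continuous at infinity, hence holomorphic there too. The equality $h(in)=1$ is clear. An isotropic line contains no non-zero real vector, so $\mathbb R^3$ injects into $V_\zeta$. Its image lies in the kernel of $h$, which has real dimension three. $\square$

At the two poles we have
$$e_2=ie_1\ \text{ in } V_0,\qquad e_2=-ie_1\ \text{ in } V_\infty. \tag{2.3}$$

Finally, the formula
$$\omega(w,w')=\det\bigl(\ell(\zeta),w,w'\bigr) \tag{2.4}$$
defines a meromorphic section of $\Lambda^2V^*$. It has no zero, and its only pole is a double pole at infinity.

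# II. Construction of the threefolds

### 3. A family of tori

**Definition.** A *datum* is a triple $(C,\zeta,f)$, where $C$ is a compact connected Riemann surface, $\zeta:C\to\mathbb P^1$ is a non-constant holomorphic map, and $f$ is a non-zero meromorphic function on $C$. We require that

(i) the zeros of $f$ are simple and lie in $\{0<|\zeta|<1\}$;

(ii) the poles of $f$ are simple and lie in $\{1<|\zeta|<\infty\}$.

The function $f$ may be constant. Fix a datum, and pull $V$, $n$, $h$ and $\omega$ back to $C$. Let $C^\circ$ be the complement of the zeros and poles of $f$. For a real number $R$, put
$$\delta=iR\,n+\frac{\log f}{2\pi i}\,e_3. \tag{3.1}$$
This is a multivalued holomorphic section of $V$ over $C^\circ$. Its determinations differ by integer multiples of $e_3$, and they all have height
$$h(\delta)=R-\frac1{2\pi}\,\frac{1-|\zeta|^2}{1+|\zeta|^2}\,\log|f|. \tag{3.2}$$
By (i) and (ii), the function $h(\delta)-R$ tends to $+\infty$ at every zero and at every pole of $f$. It is therefore bounded below on $C^\circ$. We fix $R$ so large that $h(\delta)>0$ everywhere.

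By Lemma 2.1, the vectors $e_1,e_2,e_3,\delta$ then form a real basis of each fibre. The lattice they span does not depend on the determination of $\delta$. Hence
$$X^\circ=V|_{C^\circ}\big/\bigl(\mathbb Ze_1+\mathbb Ze_2+\mathbb Ze_3+\mathbb Z\delta\bigr)\longrightarrow C^\circ \tag{3.3}$$
is a holomorphic family of compact complex two-tori, with a zero section. The group $\mathbb R^3/\mathbb Z^3=\mathbb T\times\mathbb S^1$ acts on it freely by holomorphic translations. The last factor corresponds to $e_3$.

We shall use two more objects on $X^\circ$. The first is the smooth map
$$\phi:X^\circ\longrightarrow\mathbb T,\qquad s_1e_1+s_2e_2+s_3e_3+s_4\delta\longmapsto(s_1,s_2),\qquad s_1,\dots,s_4\in\mathbb R. \tag{3.4}$$
It does not depend on the determination of $\delta$. It is $\mathbb T$-equivariant, and it vanishes on the zero section.

The second is the meromorphic three-form $\eta\wedge\omega$, where $\eta$ is any non-zero meromorphic one-form on $C$. On the total space of $V$ this form is invariant under translation by every local holomorphic section. In particular, it descends to $X^\circ$.

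*Remark.* Since $f$ has as many poles as zeros, it is the change of sign of $1-|\zeta|^2$ that allows (3.2) to stay positive. With a constant $\zeta$, a non-constant $f$ could not satisfy (i) and (ii).

### 4. The singular fibres

**Proposition 4.1.** *The family* (3.3) *extends to a holomorphic map $\pi:X\to C$, where $X=X(C,\zeta,f)$ is a compact complex threefold with the following properties.*

(i) *The added fibres are reduced and irreducible, and the zero section extends holomorphically to $C$.*

(ii) *The action of $\mathbb T\times\mathbb S^1$ extends holomorphically, and $\mathbb T$ acts freely.*

(iii) *The circle $\mathbb S^1$ has exactly one fixed point in $X/\mathbb T$ over each zero or pole of $f$. It acts freely elsewhere.*

(iv) *The form $\eta\wedge\omega$ is meromorphic on $X$, with divisor $\pi^*\bigl(\operatorname{div}\eta-2\zeta^*(\infty)\bigr)$.*

*Proof.* Let $z$ be a coordinate on a small disc $\Delta$ centred at a zero or pole of $f$, and let $\kappa=\pm1$ be the order of $f$ there. We may assume that $\zeta$ is finite and $|\zeta|\neq1$ on $\Delta$. Then $(e_1,e_3)$ is a holomorphic frame of $V$. By (2.1) and (3.1),
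$$e_2=\tau e_1+ae_3,\qquad \delta=ce_1+\Bigl(d+\frac{\kappa\log z}{2\pi i}\Bigr)e_3,$$
where $\tau,a,c,d$ are holomorphic on $\Delta$, and
$$\tau=i\,\frac{1-\zeta^2}{1+\zeta^2},\qquad \operatorname{Im}\tau=\frac{1-|\zeta|^4}{|1+\zeta^2|^2}\neq0 .$$
Write a vector of $V$ as $ue_1+ve_3$, and set
$$x=e^{2\pi i\kappa v},\qquad \alpha=e^{2\pi i\kappa a},\qquad \beta=e^{2\pi i\kappa d}.$$
Over $\Delta^*=\Delta\setminus\{0\}$, the family is the quotient of $\mathbb C\times\mathbb C^*\times\Delta^*$ by three commuting maps. They fix $z$, and they are given by
$$A_1(u,x)=(u+1,x),\qquad A_2(u,x)=(u+\tau,\alpha x),\qquad A(u,x)=(u+c,\beta zx). \tag{4.1}$$

Let $Y$ be the smooth toric surface covered by the charts $Y_m=\mathbb C^2$, $m\in\mathbb Z$, with coordinates
$$x_m=x/z^m,\qquad y_m=z^{m+1}/x. \tag{4.2}$$
The function $z=x_my_m$ is holomorphic on $Y$. Its zero fibre is a reduced infinite chain of rational curves, whose complement is $\{(x,z)\in(\mathbb C^*)^2\}$. Let $Y_\Delta$ be the part of $Y$ lying over $\Delta$.

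Multiplication of $x$ by a nowhere vanishing holomorphic function of $z$ extends to $Y_\Delta$ and preserves each chart. Multiplication of $x$ by $z$ also extends, and maps $Y_m$ onto $Y_{m+1}$. Thus the maps (4.1) extend to $\mathbb C\times Y_\Delta$. Since $\operatorname{Im}\tau\ne0$, the quotient
$$W=(\mathbb C\times Y_\Delta)/\langle A_1,A_2\rangle$$
is a complex manifold. The group $\mathbb T\times\mathbb S^1$ acts on $W$ by
$$(u,x)\longmapsto\bigl(u+s_1+s_2\tau,\ e^{2\pi i\kappa(s_2a+s_3)}x\bigr), \tag{4.3}$$
and this action commutes with $A$. It is free except along the curves $x_m=y_m=0$. Each of these curves is one $\mathbb T$-orbit, with stabilizer $\mathbb S^1$.

We now study the action of $A$ on $W$. Put
$$\lambda(u,z)=|\alpha|^{-\operatorname{Im}u/\operatorname{Im}\tau},\qquad b(z)=|\beta(z)|\,\lambda(c(z),z).$$
These functions are continuous and positive. The function $\lambda|x|$ is invariant under (4.3), and $A$ multiplies it by $\mu=b|z|$. Shrink $\Delta$ so that $\mu\le1/2$. On the part of $W$ coming from $Y_m$, consider the continuous invariant functions
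$$p_m=\lambda\, b^{-m}|x_m|,\qquad q_m=\lambda^{-1}b^{m+1}|y_m|,$$
and the set $K_m=\{p_m\le1,\ q_m\le1\}$.

Each $K_m$ is proper over $\Delta$, and $A(K_m)=K_{m+1}$. Over $\Delta^*$, the set $K_m$ is given by $\mu^{m+1}\le\lambda|x|\le\mu^m$. Together with the identity $p_mq_{m-1}=1$, this shows that the $K_m$ cover $W$. It also shows that the neighbourhood $\{p_m<2,\ q_m<2\}$ of $K_m$ meets $K_{m'}$ only if $|m-m'|\le1$. It follows that $A$ generates a free and properly discontinuous action, and that $W/\langle A\rangle$ is proper over $\Delta$. We glue this manifold to $X^\circ$. Doing so at every zero and pole of $f$ gives $X$.

The map $A$ permutes the components of the zero fibre transitively, and the zero section is $\{u=0,\ x_0=1\}$. This proves (i).

Suppose that $gw=A^rw$, with $w\in W$ and $g\in\mathbb T\times\mathbb S^1$. Then $g^Nw=A^{rN}w$ for all $N$. As $g$ preserves every $K_m$, this forces $r=0$. The stabilizers in $W/\langle A\rangle$ are therefore the same as in $W$, which proves (ii) and (iii).

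Finally, $\omega$ is a multiple of $du\wedge dx/x$ by a nowhere vanishing holomorphic function of $z$, and
$$dz\wedge du\wedge\frac{dx}{x}=\pm\,du\wedge dx_m\wedge dy_m .$$
This proves (iv) near the added fibres. Elsewhere it follows from (2.4). $\square$

We call the added fibres the *nodal fibres*.

### 5. The first family: regluing a fibre

Let $k\ge1$. Take $C=\mathbb P^1$ with coordinate $t$, and
$$\zeta=t,\qquad f=\prod_{r=1}^k\frac{t-a_r}{t-b_r},\qquad 0<|a_r|<1<|b_r|,$$
where the points $a_r,b_r$ are distinct. This is a datum. Let $X$ be the associated threefold.

Choose a disc $\Delta$ centred at $t=1$ which contains none of the points $0,\infty,a_r,b_r$. Choose a coordinate identifying it with $\{|z|<2\}$, with $z=0$ at $t=1$, and a determination of $\delta$ on it. The expression
$$\frac{\log z}{2\pi i}\,\delta(z) \tag{5.1}$$
changes by the period $\delta$ when $z$ turns around the origin. It is therefore a well-defined holomorphic section of $X$ over $\Delta^*$.

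**Definition.** The threefold $X_{0,k}$ is obtained by gluing $\pi^{-1}(\Delta)$ to $\pi^{-1}(\mathbb P^1\setminus\{1\})$, over $\Delta^*$, through translation by (5.1).

This translation commutes with $\mathbb T\times\mathbb S^1$ and preserves $dt\wedge\omega$. Hence $X_{0,k}$ is a $\mathbb T$-threefold, and statement (iii) of Proposition 4.1 still holds for it. By statement (iv), a canonical divisor is
$$K_{X_{0,k}}=-4F_\infty, \tag{5.2}$$
where $F_\infty$ is the fibre over infinity. By (2.3), the orbits over $t=0$ are complex of sign $+1$, and the orbits over $t=\infty$ are complex of sign $-1$.

### 6. The second family: a Kummer construction

Let $j\ge1$ and $k\ge0$. Choose a polynomial $P$ of degree $4j$ with simple roots. Let $C$ be the compact curve $y^2=P(t)$, and let $\iota(t,y)=(t,-y)$. The involution $\iota$ fixes the $4j$ zeros of $y$ and exchanges the two points $\infty_\pm$ at infinity. Take
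$$\zeta=y,\qquad f=\prod_{r=1}^k\frac{t-a_r}{t-b_r},\qquad 0<|P(a_r)|<1<|P(b_r)|,$$
where the points $a_r,b_r$ are distinct. This is a datum, and $f$ has $2k$ zeros and $2k$ poles on $C$. Let $X$ be the associated threefold.

**Lemma 6.1.** *The involution $\iota$ lifts to a holomorphic involution $I$ of $X$ which commutes with $\mathbb T$. It preserves the map $\phi$, the zero section, and the form $\Omega=y^{-1}dt\wedge\omega$. Its fixed set consists of $16j$ complex orbits of sign $+1$. If $g\in\mathbb T$ and $I(w)=gw$ for some $w\in X$, then $g=0$.*

*Proof.* Let $J=\operatorname{diag}(1,1,-1)$. From (2.1),
$$J\ell(\zeta)=\ell(-\zeta),\qquad Jn(\zeta)=-n(-\zeta).$$
Thus $J$ induces a holomorphic involution of $V$ covering $\iota$. It fixes $e_1$ and $e_2$, and sends $e_3$ to $-e_3$. Since $f\circ\iota=f$, it sends $\delta$ to $-\delta$ modulo $\mathbb Ze_3$. It therefore descends to an involution $I$ of $X^\circ$ which commutes with $\mathbb T$ and preserves $\phi$ and the zero section. It changes the signs of both $\omega$ and $y^{-1}dt$, so it preserves $\Omega$.

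Near two nodal fibres exchanged by $\iota$, use the same coordinate $z$, pulled back from $\mathbb P^1$. Then $I$ reads $(u,x)\mapsto(u,1/x)$. By (4.2), $x_m\circ I=y_{-m-1}$ and $y_m\circ I=x_{-m-1}$. Hence $I$ extends holomorphically to $X$.

If $I(w)=gw$, then $w$ lies over a zero of $y$. There $\ell=(1,i,0)$ and $n=e_3$, so $\delta\in\mathbb Ce_3$. The fibre is thus a product $E\times E'$ of elliptic curves, where $E$ has periods $e_1,e_2$ and $E'$ has periods $e_3,\delta$. The group $\mathbb T$ acts simply transitively on $E$, and $I$ acts as $(\mathrm{id},-\mathrm{id})$. It follows that $g=0$, and that $I$ fixes exactly four orbits in this fibre. They have sign $+1$ by (2.3). $\square$

Let $\widehat X$ be the blow-up of $X$ along these $16j$ orbits. The involution acts by $-1$ on their normal bundles. It therefore lifts to $\widehat X$, with the exceptional divisors as its fixed set.

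**Definition.** For $j\geq 1$ and $k\geq 0$, we set $X_{j,k}=\widehat X/I$.

This is a smooth complex threefold fibred over $\mathbb P^1$. It is a $\mathbb T$-threefold by the last assertion of Lemma 6.1. The strict transform of the zero section descends to a section over $\mathbb P^1$. The map $\phi$ descends to a continuous map on the complement of the nodal fibres.

The pull-back of $\Omega$ vanishes to order one along the exceptional divisors, which form the ramification divisor of $\widehat X\to X_{j,k}$. So $\Omega$ descends to a form with neither zeros nor poles along their images. On $C$ we have
$$\operatorname{div}(y^{-1}dt)=(2j-2)(\infty_++\infty_-),\qquad \zeta^*(\infty)=2j(\infty_++\infty_-).$$
Proposition 4.1 (iv) now gives the canonical divisor
$$K_{X_{j,k}}=-(2j+2)F_\infty. \tag{6.1}$$

# III. The underlying smooth manifolds

### 7. Topology of the orbit spaces

In this section, $j$ and $k$ are non-negative integers, not both zero, and $M_{j,k}=X_{j,k}/\mathbb T$. When $j=0$, the zero section and the map $\phi$ are those of the piece lying over $\mathbb P^1\setminus\{1\}$.

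In that case we shall use the loop
$$m(\theta)=\theta\,\delta\bigl(e^{2\pi i\theta}\bigr),\qquad 0\le\theta\le1, \tag{7.1}$$
which lies over the circle $|z|=1$. By (5.1), it bounds a disc in the zero section of the other piece $\pi^{-1}(\Delta)$. This disc meets the reglued fibre once, transversally.

**Proposition 7.1.** *The $\mathbb T$-threefold $X_{j,k}$ is split, and $M_{j,k}$ is spin.*

*Proof.* Let $U$ be the complement in $X_{j,k}$ of the nodal fibres and, if $j=0$, of the reglued fibre. The map $\phi$ induces a homomorphism $H_1(U,\mathbb Z)\to\mathbb Z^2$, which is the identity on an orbit.

The removed fibres are irreducible divisors. Hence $H_1(X_{j,k},\mathbb Z)$ is the quotient of $H_1(U,\mathbb Z)$ by one meridian for each of them. For a nodal fibre we can take the meridian in the zero section, where $\phi$ vanishes. For the reglued fibre we can take the loop (7.1), on which $\phi$ vanishes by (3.4). So the homomorphism factors through $H_1(X_{j,k},\mathbb Z)$, and Lemma 1.1 applies.

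By (5.2) and (6.1), the first Chern class of $X_{j,k}$ is even. Thus $M_{j,k}\times\mathbb T$ is spin, and so is $M_{j,k}$. $\square$

**Proposition 7.2.** *The manifold $M_{j,k}$ is simply connected.*

*Proof.* Outside a finite subset of $\mathbb P^1$, the map $M_{j,k}\to\mathbb P^1$ is a locally trivial bundle with a section. Its fibre is the real two-torus with periods $e_3$ and $\delta$. The complement of this bundle in $M_{j,k}$ is a finite union of submanifolds of codimension at least two. Hence $\pi_1(M_{j,k})$ is generated by the loops $e_3$ and $\delta$ of one fibre, together with loops contained in the section. The latter are trivial, because the section extends to $\mathbb P^1\setminus\{1\}$ if $j=0$, and to $\mathbb P^1$ if $j\ge1$.

Suppose that $j=0$. The loop $e_3$ is an orbit of a circle action which has a fixed point, since $k\ge1$. It is therefore trivial. The loop (7.1) is trivial too, and it is homotopic to the product of $\delta$ with a loop in the section. So $\delta$ is trivial.

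Suppose that $j\ge1$. In $X/\mathbb T$, move the two generating loops through smooth fibres into a fibre $E'$ over a zero of $y$, avoiding the fixed points of $I$. This homotopy lifts to $\widehat X/\mathbb T$ and ends in the strict transform of $E'$. The image of that strict transform in $M_{j,k}$ is the sphere $E'/\pm1$. Both loops are therefore trivial in $M_{j,k}$. $\square$

**Lemma 7.3.** *Let $N$ be a closed oriented four-manifold with a circle action which is free outside $r$ fixed points. Then $\chi(N)=r$ and $\sigma(N)=0$.*

*Proof.* The first equality is the Poincaré–Hopf theorem. At a fixed point $p$, write the weights as $(1,\varepsilon_p)$ in oriented coordinates, with $\varepsilon_p=\pm1$. Bott's residue formula [Bo], applied to the classes $1$ and $p_1$, gives
$$0=\sum_p\varepsilon_p,\qquad p_1[N]=\sum_p2\varepsilon_p .$$
Hence $3\sigma(N)=p_1[N]=0$. $\square$

**Proposition 7.4.** *We have*
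$$\chi(M_{j,k})=24j+2k,\qquad\sigma(M_{j,k})=-16j. \tag{7.2}$$

*Proof.* For $j=0$, this follows from Proposition 4.1 (iii) and Lemma 7.3.

Let $j\ge1$, and use the notation of Section 6. The same two results give $\chi(X/\mathbb T)=4k$ and $\sigma(X/\mathbb T)=0$. Put $\widehat M=\widehat X/\mathbb T$, and let $\Sigma\subset\widehat M$ be the union of the $16j$ exceptional spheres. By Lemmas 1.2 and 6.1,
$$\chi(\widehat M)=4k+16j,\qquad\sigma(\widehat M)=-16j,\qquad\chi(\Sigma)=32j,\qquad\Sigma\cdot\Sigma=-16j.$$
By Lemma 6.1, the map $\widehat M\to M_{j,k}$ is a double cover ramified exactly along $\Sigma$. The Riemann–Hurwitz formula and Hirzebruch's signature formula for double covers [Hi] read
$$\chi(\widehat M)=2\chi(M_{j,k})-\chi(\Sigma),\qquad\sigma(\widehat M)=2\sigma(M_{j,k})-\Sigma\cdot\Sigma .$$
They give (7.2). $\square$

### 8. The existence theorem

We use the following classical results. All four-manifolds here are closed, smooth, oriented and simply connected. Such a manifold is spin exactly when its intersection form is even.

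(a) An indefinite unimodular form is determined by its rank, its signature and its parity [M-H]. A definite intersection form of such a manifold is diagonalizable over $\mathbb Z$ [Do].

(b) The signature of a spin four-manifold is divisible by $16$ [Ro].

(c) Two four-manifolds with isomorphic intersection forms are smoothly $h$-cobordant [Wa].

(d) A smooth $h$-cobordism of dimension at least six, with finitely generated free abelian fundamental group, is a product [Mi].

**Theorem 8.1.** *Let $M$ be a closed, simply connected, smooth four-manifold. Suppose that $M$ is not spin, or that $2\chi(M)\ge3|\sigma(M)|$. Then:*

(i) *There is a split $\mathbb T$-threefold whose orbit space is $h$-cobordant to $M$.*

(ii) *The smooth manifold $M\times\mathbb S^1\times\mathbb S^1$ admits a complex structure.*

*Proof.* Orient $M$ so that $\sigma(M)\le0$.

Suppose first that $M$ is spin. By (b), $\sigma(M)=-16j$ with $j\ge0$. The Euler characteristic $\chi(M)=2+b_2(M)$ is positive and even, and it is at least $24j$ by hypothesis. So $\chi(M)=24j+2k$, with $k\ge0$ and $(j,k)\ne(0,0)$. By Section 7, the manifold $M_{j,k}$ is simply connected and spin, with the same Euler characteristic and signature as $M$. The two intersection forms have rank $24j+2k-2$. This rank is zero if $(j,k)=(0,1)$, and greater than $16j$ otherwise. The forms are thus both zero or both indefinite, and they are isomorphic by (a). The threefold $X_{j,k}$ is split, so (c) gives (i).

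Suppose now that $M$ is not spin. By (a), its form is $p\langle1\rangle\oplus q\langle-1\rangle$ for some $p,q\ge0$. The threefold $X_{0,1}$ is split, and its orbit space is simply connected with zero intersection form. By Section 5 it contains infinitely many complex orbits of each sign. Blow up $p$ orbits of sign $-1$ and $q$ orbits of sign $+1$. By Lemma 1.2 we obtain a split $\mathbb T$-threefold whose orbit space is simply connected and has the form of $M$. Again (c) gives (i).

Finally, let $M'$ be the orbit space provided by (i), and let $H$ be an $h$-cobordism from $M$ to $M'$. By (d), the cobordism $H\times\mathbb T$ is a product. So $M\times\mathbb T$ is diffeomorphic to the complex manifold $M'\times\mathbb T$. $\square$

The torus action also gives an extension of the Calabi–Eckmann theorem [C-E].

**Corollary 8.2.** *Under the hypothesis of Theorem 8.1, the manifold $M\times\mathbb S^{2a-1}\times\mathbb S^{2b-1}$ admits a complex structure for all $a,b\ge1$.*

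*Proof.* Let $X\cong M'\times\mathbb T$ be given by Theorem 8.1 (i). The two generators of the action are commuting holomorphic vector fields on a compact manifold. The action therefore extends to a holomorphic action of $\mathbb C^2/\mathbb Z^2=(\mathbb C^*)^2$. Form the associated holomorphic bundle over $\mathbb P^{a-1}\times\mathbb P^{b-1}$:
$$Z=\bigl(X\times(\mathbb C^a\setminus\{0\})\times(\mathbb C^b\setminus\{0\})\bigr)\big/(\mathbb C^*)^2 .$$
As a smooth manifold,
$$Z\cong\bigl(X\times\mathbb S^{2a-1}\times\mathbb S^{2b-1}\bigr)\big/\mathbb T\cong M'\times\mathbb S^{2a-1}\times\mathbb S^{2b-1}.$$
By (d), we may replace $M'$ with $M$. $\square$

*Remark.* The hypothesis of Theorem 8.1 holds for $M\#\mathbb{CP}^2$, whatever the closed simply connected four-manifold $M$. It also holds after a connected sum with enough copies of $\mathbb S^2\times\mathbb S^2$. For example, one copy suffices for $K3\#K3$.
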